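# Steady Boltzmann Flows of Arbitrary Amplitude past an Obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct bounded steady solutions of the hard-sphere Boltzmann equation outside an impermeable, diffusely reflecting body, with no smallness assumption and no truncation of the collision kernel. For every body and every Knudsen number there are flows of every amplitude above the equilibrium value, where amplitude measures the peak collision frequency. They converge uniformly to the free stream at infinity. More generally, solutions exist along any path of Mach numbers, Knudsen numbers and wall temperatures issued from equilibrium, unless this one macroscopic quantity becomes unbounded. The main tools are a nonlinear Sobolev inequality for the product $F(v)F(-v)$ and a Liouville theorem valid at subsonic, sonic and supersonic speeds.

## 1. Introduction

### 1.1. Background

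A stream of hard spheres passing a body at rest is described by
$$v\cdot\nabla_xF=\kappa Q(F,F)\ \text{ in }\Omega^c\times\mathbb R^3,\qquad \lim_{|x|\to\infty}F=M:=\mu(v-U).\tag{1.1}$$
Here $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, the Knudsen number is $1/\kappa$, and the Mach number is $\sqrt{3/5}\,|U|$. The body $\Omega$ is a nonempty bounded open $C^2$ set, and $\Omega^c=\mathbb R^3\setminus\bar\Omega$ is connected.

Put $dm=|(v-v_*)\cdot\omega|\,d\omega\,dv_*$, $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Then $Q(f,g)=Q^+(f,g)-f\nu_g$, where
$$Q^+(f,g)=\int f'g_*'\,dm,\qquad \nu_g=2\pi\int|v-v_*|g_*\,dv_*.$$
The constructions recalled in Section 1.6 treat $F$ as a small perturbation of a Maxwellian. Our aim is to leave that regime.

### 1.2. Basic Notation

We write $a\wedge b=\min(a,b)$, $B_r=\{|\cdot|<r\}$, and
$$[f]=\int(1+|v|)|f|\,dv,\qquad N(F)=\sup_x\,[F(x)],\qquad H(f,g)=\|\sqrt f-\sqrt g\|_{L^2_v}.$$
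We call $N(F)$ the *amplitude*. It measures the peak collision frequency, since $\pi N(F)\le\sup_{x,v}\nu_F/(1+|v|)\le2\pi N(F)$. Set
$$d_f(v)=\int\big(\sqrt{f'f_*'}-\sqrt{ff_*}\big)^2dm,\qquad D(f)=\int d_f\,dv.$$
The entropy production dominates $D(f)$. By Cauchy–Schwarz,
$$|Q(f,f)|\le d_f+2(f\nu_fd_f)^{1/2}.\tag{1.2}$$

A *Maxwellian* is a function $\mathcal M=\exp(a+\beta\cdot v-\alpha|v|^2)$ with $\alpha>0$. Sets of Maxwellians carry the topology of the parameters. A *barrier* is a function $W=A(1\wedge|v|^{-k})$ with $k\ge22$. Norms and averages $\langle\cdot\rangle$ on $\mathbf S^2$ use the normalized measure.

### 1.3. Boundary condition

Let $n$ be the unit normal pointing into $\Omega$, and let $\theta\in C(\partial\Omega)$ be a positive wall temperature. Diffuse reflection means that for $n\cdot v<0$,
$$F=M^wj_F,\qquad M^w=\frac{e^{-|v|^2/2\theta(x)}}{2\pi\theta(x)^2},\qquad j_F(x)=\int_{n\cdot v>0}F\,n\cdot v\,dv.\tag{1.3}$$
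In particular no mass crosses the wall.

Let $t_b=\inf\{t>0:x-tv\in\Omega\}$ and $x_b=x-t_bv$. The equation $\lambda(F-M)+v\cdot\nabla_xF=\kappa(q-\nu F)$ with wall data $M^wj$ has the mild form
$$F(x,v)=\mathbf 1_{t_b<\infty}E(t_b)M^w(x_b,v)j(x_b)+\int_0^{t_b}E(t)(\lambda M+\kappa q)(x-tv,v)\,dt,\tag{1.4}$$
where $E(t)=\exp\big(-\int_0^t(\lambda+\kappa\nu)(x-sv,v)\,ds\big)$.

**Definition 1.1.** A *steady flow* with data $(\kappa,U,\theta)$ is a function $F\ge0$ with the following properties.

- It satisfies (1.4) everywhere with $\lambda=0$, $q=Q^+(F,F)$, $\nu=\nu_F$ and $j=j_F$.
- It lies below a barrier, and $x\mapsto F(x)\in L^1_v$ is continuous up to the wall.
- $\int D(F)\,dx<\infty$, and $\sup_v|F(x,v)-M(v)|\to0$ as $|x|\to\infty$.

### 1.4. Main result

**Theorem 1.2** (Global continuation). *Let $(\kappa_\tau,U_\tau,\theta_\tau)$, $0\le\tau\le1$, be a continuous path of data with $\kappa_\tau>0$ and $U_0=0$. Suppose that $\theta_\tau\equiv1$ whenever $U_\tau=0$. For every $\Lambda>[\mu]$, at least one of the following holds.*

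1. *There is a steady flow at $\tau=1$ with $N(F)\le\Lambda$.*
2. *There is a steady flow at some $\tau$ with $N(F)=\Lambda$.*

*In both cases the exponent of the barrier can be taken arbitrarily large, $\nu_F\ge c(1+|v|)$ for some $c>0$, and*
$$\kappa\int D(F)\,dx\le I(F):=\int_{\partial\Omega}\int\Big(U\cdot v+\big(\tfrac1\theta-1\big)\tfrac{|v|^2}2\Big)F\,n\cdot v\,dv\,dS.\tag{1.5}$$

**Theorem 1.3** (Flows of arbitrary amplitude).

*(a) Fix any $\kappa>0$, a unit vector $e$, and $\theta\equiv1$. For every $\Lambda>[\mu]$ there are $s>0$ and a steady flow with $U=se$ and $N(F)=\Lambda$. Its drag $I(F)/s$ is positive.*

*(b) Let $\Omega$ be convex, and fix any $U\ne0$ and any $\theta$. For every $\Lambda>\Lambda_0(U,\theta)$ there are $\kappa>0$ and a steady flow with data $(\kappa,U,\theta)$ such that $\max\{\kappa,N(F)\}=\Lambda$.*

**Theorem 1.4** (Decay and Liouville theorem). *Let $U\neq0$. Suppose that $F\ge0$ lies below a barrier, solves $v\cdot\nabla_xF=\kappa Q(F,F)$ for $|x|>r_0$, has $\int_{|x|>r_0}D(F)\,dx<\infty$, and tends to $M$ uniformly at infinity. Then $H(F,M)\in L^{5/2}(|x|>r_0)$. If the equation holds in all of $\mathbb R^3$, then $F\equiv M$.*

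**Remark 1.5.** We do not prove existence for every prescribed pair $(\kappa,U)$. Nor do we show that $s\to\infty$ in (a), or $\kappa\to\infty$ in (b), as $\Lambda\to\infty$. Theorem 1.2 reduces these questions to an a priori bound on $N$, which we leave open. The three theorems assume no such bound.

### 1.5. Mathematical difficulty

A bound on $N$ controls the total entropy production. In an unbounded domain this does not obviously rule out huge regions of vacuum or of nearly monokinetic gas, where entropy production is cheap and the $L^\infty$ theory fails. The linear $L^2$–$L^3$–$L^6$ splitting of Jung [18] replaces the Poincaré inequality near equilibrium, but does not apply to such states.

We use the identity
$$\mathcal M(r\omega)\mathcal M(-r\omega)=e^{2a-2\alpha r^2}.$$
Both factors of $F(x,r\omega)F(x,-r\omega)$ are transported along the same line, and their product is independent of $\omega$ at every local equilibrium. The product therefore behaves like the solution of a scalar transport equation with isotropic equilibria. Unlike the velocity field, it can be truncated. This gives a Sobolev inequality that bounds the volume of the degenerate region.

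A second difficulty is that the peak of $[F(x)]$ might escape to infinity along approximate solutions. It would leave behind a steady flow in $\mathbb R^3$ with no obstacle, and Theorem 1.4 shows that such a flow is constant.

### 1.6. Historical background

For incompressible fluids, Leray [19] constructed large steady exterior flows, and Finn [11] and Babenko [4] described them at infinity. For (1.1), Ukai and Asano [25] proved existence and stability for small $U$, and small temperature variations were treated in [26]. Esposito, Guo and Marra [10] obtained the hydrodynamic limit at small Reynolds number. The time-dependent diffusive expansion is due to Jung [18] and Guo and Jung [14]. Dong, Ni and Zhang [8] recently treated small wall-driven flows with $U=0$. All these kinetic results are perturbative.

For large data, Arkeryd and Nouri found $L^1$ solutions in a slab [2], and in bounded domains with a kernel truncated at small velocities [3]. Regularity conditional on macroscopic or concentration bounds is studied for the evolution problem in [17, 15]. The form of our alternative goes back to [20, 24].

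Several classical ideas enter the proof: Carleman's tail estimate [6, 1], Lions' compactness argument for the gain term [21], and the spreading of positivity [23, 22]. Section 6 follows Galdi [12, Chapter X] in treating convection as a small linear term, with a symbol estimate in the spirit of [9, 10].

Section 2 deals with the collision operator, and Section 3 with the entropy of an approximate problem. Sections 4 and 5 give uniform pointwise and far-field bounds. Theorem 1.4 is proved in Section 6, and the flows are constructed in Section 7.

## 2. Estimation of the Collision Operator

We need two facts about functions of $v$ alone.

**Proposition 2.1.** *Let $\Lambda,c>0$, $k\ge k_0(\Lambda,c)$ and $A\ge A_0(k,\Lambda,c)$. If $0\le g\le W$ and $[g]\le\Lambda$, then $Q^+(g,g)\le c(1+|v|)W$. Moreover, every barrier satisfies $Q^+(W,W)\lesssim(1+|v|)W$.*

For $L\ge1$ and $\omega\in\mathbf S^2$ define
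$$J_f(\omega)=\int_1^2\big(f(r\omega)\wedge L\big)\big(f(-r\omega)\wedge L\big)dr,\qquad \Theta_f=1\wedge2(1-J_f/J_M)_+.$$
Here $J_M=(2\pi)^{-3}e^{-|U|^2}\int_1^2e^{-r^2}dr$. Thus $\Theta_M=0$, and $\Theta_{\mathcal M}$ is constant in $\omega$ for every Maxwellian $\mathcal M\le L$. Since $z\mapsto z^2\wedge L$ is Lipschitz,
$$\|\Theta_f-\Theta_g\|_{L^2(\mathbf S^2)}\lesssim H(f,g).\tag{2.1}$$

**Proposition 2.2.** *Fix $\Lambda$ and a bound on $|U|$. There are $L,\delta,c,C>0$ and a compact set $\mathcal K$ of Maxwellians below $L$ with the following property. Every bounded $f\ge0$ with $[f]\le\Lambda$ and $D(f)\le\delta$ satisfies (G) or (B):*

*(G) $H(f,\mathcal M)^2\le CD(f)$ for some $\mathcal M\in\mathcal K$, and $Q^+(f,f)\ge c$ on $B_3$.*

*(B) $\|1-\Theta_f\|_{L^2(\mathbf S^2)}\le10^{-2}$.*

We start with three lemmas.

**Lemma 2.3.** *For $f,g\in L^1\cap L^2$, the function $Q^+(f,g)=Q^+(g,f)$ has a continuous representative, which we always use, and*
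$$\|Q^+(f,g)\|_\infty\lesssim(\|f\|_1\|g\|_1)^{1/3}(\|f\|_2\|g\|_2)^{2/3}.\tag{2.2}$$
*If $f_n$ is bounded and tight in $L^1$ and $f_n\rightharpoonup f$ in $L^2$, then $Q^+(f_n,f_n)\to Q^+(f,f)$ locally uniformly.*

*Proof.* Carleman's representation reads
$$Q^+(f,g)(v)=2\int\frac{f(v+a)}{|a|}\int_{a^\perp}g(v+b)\,db\,da=2\iint f(v+a)g(v+b)\delta_0(a\cdot b)\,da\,db,\tag{2.3}$$
which is symmetric. For test functions the Fourier slice theorem turns it into
$$\frac1\pi\int_{\mathbb R}\int f(v+a)\,\widehat{g(v+\cdot)}(ta)\,da\,dt.$$
The inner integral is at most $C\min\{\|f\|_1\|g\|_1,\ |t|^{-3/2}\|f\|_2\|g\|_2\}$. Integration in $t$ and density give (2.2) and continuity.

If $v_n\to v$, the Fourier transforms of $f_n(v_n+\cdot)$ converge boundedly and locally uniformly. So the inner integral converges for each $t$, and dominated convergence proves the last claim. ∎

**Lemma 2.4.** *Let $\mathcal K_0$ be a compact set of Maxwellians and $\mathcal K$ a compact neighborhood of it. If $\inf_{\mathcal K_0}H(f,\cdot)$ is small enough, then $H(f,\mathcal M)^2\lesssim D(f)$ for some $\mathcal M\in\mathcal K$.*

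*Proof.* Let $\mathcal M$ minimize $H(f,\cdot)$ on $\mathcal K$. It is an interior point. Hence $u=\sqrt f-\sqrt{\mathcal M}$ is orthogonal to $\sqrt{\mathcal M}\,\mathrm{span}\{1,v,|v|^2\}$. With $\psi=u/\sqrt{\mathcal M}$,
$$\sqrt{f'f_*'}-\sqrt{ff_*}=\sqrt{\mathcal M\mathcal M_*}\,(\psi'+\psi_*'-\psi-\psi_*)+(u'u_*'-uu_*).$$
Take $L^2$ norms for the smaller measure $dm\,dv/\max(1,|v-v_*|)$. The last term has norm $O(\|u\|_2^2)$. The linearized operator with isotropic kernel $1\wedge|v-v_*|$ has a spectral gap in $L^2(\mathcal M\,dv)$ [5, Theorem 1.1], uniformly on $\mathcal K$ by scaling. Thus $\sqrt{D(f)}\ge c\|u\|_2-C\|u\|_2^2$. ∎

**Lemma 2.5.** *Suppose $f_n\ge0$, $[f_n]\le\Lambda$ and $D(f_n)\to0$. Along a subsequence, either $\sqrt{f_n}\to0$ in $L^1_{loc}$, or $H(f_n,\mathcal M)\to0$ for a Maxwellian with $[\mathcal M]\le\Lambda$.*

*Proof.* We may assume $g_n:=\sqrt{f_n\mu}\rightharpoonup g$ in $L^2$. If $g=0$, the first case holds.

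Otherwise $\nu_{g_n}\to\nu_g>0$ and $Q^+(g_n,g_n)\to Q^+(g,g)$ locally uniformly. Since $\mu'\mu_*'=\mu\mu_*$, we also have $|Q(g_n,g_n)|\lesssim\sqrt{d_{f_n}}\to0$ in $L^2$. Hence $g_n=(Q^+-Q)(g_n,g_n)/\nu_{g_n}$ converges in $L^2_{loc}$. By the moment bound, $\sqrt{f_n}$ converges in $L^2$.

Fatou's lemma gives $g'g_*'=gg_*$. A nonzero nonnegative solution of this identity with finite moments is a Maxwellian (see [7, 21]). Hence the integrable function $g^2/\mu$ is a Maxwellian too. ∎

*Proof of Proposition 2.1.* By (2.2), $Q^+(g,g)\lesssim\|g\|_\infty^{2/3}\|g\|_1^{4/3}$. Let $k\le r\le|v|\le2r$, and split $g=g_0+g_1$ with $g_0=g\mathbf 1_{B_{r/k}}$. Conservation of energy gives $Q^+(g_0,g_0)(v)=0$.

For $|u|\le|v|/k$, the plane through $v$ orthogonal to $v-u$ lies at distance at least $|v|\sqrt{1-k^{-2}}$ from the origin. The integral of $W$ over it is at most $CA|v|^{2-k}/k$. So (2.3) yields
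$$Q^+(g_0,g_1)(v)\le C\Lambda k^{-1}|v|W(v),$$
with $C$ absolute. Next, $\|g_1\|_\infty\le C_kAr^{-k}$ and $\|g_1\|_1\le\min\{k\Lambda/r,\ C_kAr^{3-k}\}$. Therefore
$$Q^+(g_1,g_1)\le C_k(Ar^{-k})^{2/3}(Ar^{3-k})^{1/3}\Lambda/r\le C_k\Lambda W(v).$$

Choose $k$ large, and then $V$ large. This proves the bound for $|v|\ge V$, whatever $A$ is. For $|v|\le V$ use $CA^{2/3}\Lambda^{4/3}\le cAV^{-k}$, which holds for large $A$. The same estimates with $g=W$ give the last claim. ∎

*Proof of Proposition 2.2.* Let $J_0>0$ be the minimum of $J_M$ over the allowed $U$. Let $\mathcal K_0$ consist of the Maxwellians with $[\mathcal M]\le\Lambda$ and $\int_1^2e^{2a-2\alpha r^2}dr\ge J_0/4$. On this set
$$a-\alpha\ge-C,\qquad e^{a+|\beta|^2/4\alpha}\alpha^{-3/2}\le C.$$
Hence $e^\alpha\alpha^{-3/2}\le C$, and it follows that $\mathcal K_0$ is compact. Let $\mathcal K$ be a compact neighborhood of it, and let $L\ge1$ bound its elements.

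Suppose $D(f_n)\to0$, while $f_n$ satisfies neither (B) nor the first part of (G). Apply Lemma 2.5. A limit in $\mathcal K_0$ contradicts Lemma 2.4. In every other case $J_{f_n}$ converges in $L^1(\mathbf S^2)$ to a function bounded by $J_0/4$. Then $\Theta_{f_n}\to1$ in $L^2$, again a contradiction.

Finally, when the first part of (G) holds and $\delta$ is small, $f\wedge\mathcal M$ is close to $\mathcal M$ in $L^1\cap L^2$. Since $Q^+(\mathcal M,\mathcal M)=\nu_{\mathcal M}\mathcal M$, the second part follows from (2.2) and the monotonicity of $Q^+$. ∎

## 3. Entropy estimate

We approximate $\Omega^c$ by $\Omega_R^c=(\mathbb R^3/R\mathbb Z^3)\setminus\bar\Omega$, on which $|x|$ denotes the distance to the origin. The approximate problem is
$$\lambda(F-M)+v\cdot\nabla_xF=\kappa Q(F,F),\qquad\lambda=1/R,\tag{3.1}$$
with the wall condition (1.3). Its solutions are understood to be nonnegative, mild and below some barrier.

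**Proposition 3.1.** *Let $h=F\log(F/M)-F+M$. Wherever (3.1) holds, with any $\lambda\ge0$,*
$$\operatorname{div}_x\int vh\,dv+\kappa D(F)+4\lambda H(F,M)^2\le0.\tag{3.2}$$
*A solution on $\Omega_R^c$ with $N(F)\le\Lambda$ satisfies*
$$\int\big(\kappa D(F)+4\lambda H(F,M)^2\big)dx\le\min\{C|\partial\Omega|,\ I(F)\},\tag{3.3}$$
*where $C$ depends only on $\Lambda$ and on bounds for $|U|$, $\theta$ and $1/\theta$.*

*Proof.* Apply the chain rule along characteristics to the relative entropy of $F_\eta=F+\eta M$. With $Y=F_\eta F_{\eta*}$,
$$-\int Q(F,F)\log F_\eta\,dv=\tfrac14\iint(Y'-Y)\log(Y'/Y)\,dm\,dv+O(\eta|\log\eta|).$$
Use $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ here and in the damping term. Letting $\eta\to0$ gives (3.2). It also bounds the left side of (3.3) by $-\int_{\partial\Omega}\int h\,n\cdot v$.

Since $h\ge0$, we may drop the part $n\cdot v>0$. On the other part $F=M^wj_F$ with $j_F\le\Lambda$. This gives the first bound.

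For the second, Jensen's inequality and (1.3) give the Darrozes–Guiraud inequality $\int F\log(F/M^w)\,n\cdot v\,dv\ge0$. Also $\int F\,n\cdot v\,dv=0$ and $\int_{\partial\Omega}U\cdot n=0$. What remains is $-\iint F\log(M^w/M)\,n\cdot v=I(F)$. ∎

## 4. $L^\infty$ Estimate

Fix $\Lambda$ and a compact set of data with $\kappa>0$. The central estimate excludes vacuum. Its constants are independent of $R$ and of the barrier above $F$.

**Proposition 4.1.** *There are $C,c_0,r_0>0$ such that, for large $R$, every solution of (3.1), (1.3) with $N(F)\le\Lambda$ has the following properties.*

1. *$F(x)$ satisfies (G) outside a set of volume at most $C$.*
2. *$F\ge c_0$ for $|x|\ge r_0$ and $|v|\le3$.*
3. *$\nu_F\ge c_0(1+|v|)$ everywhere.*

*The constants can be taken uniform over convex $\Omega\subset B_1$.*

*Proof.* **Step 1)** *Volume of the degenerate set.* Let $\mathcal G$ be the set where $D(F)\le\delta$ and (G) holds, and let $\mathcal B$ be the rest of $\{D(F)\le\delta\}$. By (3.3), $|\{D(F)>\delta\}|\le C$.

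Let $0\le\zeta\le1$ be smooth, vanish near $\Omega$, and equal one outside a fixed ball. Put $\Theta(x,\omega)=\zeta\Theta_{F(x)}(\omega)$ and $S=\omega\cdot\nabla_x\Theta$. Only values $F\le L$ contribute to the derivative, so (1.2) gives
$$|S|\lesssim|\nabla\zeta|+\int_{1<|r|<2}\big(d_F+\sqrt{d_F}+\lambda|\sqrt F-\sqrt M|\big)(x,r\omega)\,dr.$$
By (3.3), $S=S_1+S_2$ with $\|S_1\|_{L^1}+\|S_2\|_{L^2}\le C$. By Proposition 2.2 and (2.1),
$$\|\Theta-\langle\Theta\rangle\|_{L^2_{x,\omega}}^2\le C+10^{-4}|\mathcal B|.\tag{4.1}$$

Averaging $\omega_iS$ over the sphere gives
$$\tfrac13\partial_i\langle\Theta\rangle=\langle\omega_iS\rangle-\partial_j\big\langle\omega_i\omega_j(\Theta-\langle\Theta\rangle)\big\rangle.$$
Hence $\langle\Theta\rangle=\bar\Theta+g_1+g_2+g_3$, where $\bar\Theta$ is the mean over the torus,
$$g_l=3\Delta^{-1}\operatorname{div}\langle\omega S_l\rangle\quad(l=1,2),\qquad\|g_3\|_2\le3\|\Theta-\langle\Theta\rangle\|_2.$$
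The kernel of $\nabla\Delta^{-1}$ is $O(|x|^{-2})$ uniformly in $R$. So $\|g_1\|_{L^{3/2,\infty}}+\|g_2\|_{L^6}\le C$. By (2.1) and (3.3), $\bar\Theta\lesssim R^{-3/2}\lambda^{-1/2}=R^{-1}$, which is below $1/8$ for large $R$.

On $\mathcal B\cap\{\zeta=1\}$ we have $\langle\Theta\rangle\ge1/2$, so some $|g_l|\ge1/8$. Chebyshev's inequality and (4.1) give
$$|\mathcal B|\le C+576\cdot10^{-4}|\mathcal B|.$$
This proves (1).

**Step 2)** *Positivity far from the body.* By (2.3), for any ball $B$ the continuous function $Q^+(\mathbf 1_B,\mathbf 1_B)$ is positive on the concentric open ball with $\sqrt2$ times the radius.

Let $\operatorname{dist}(x,\Omega)>r$. Outside a set of directions of measure $O(r^{-3})$, the set $\mathcal G$ fills half of the segment $\{x-s\omega:r/2\le s\le r\}$. For these directions and speeds in $[1/r,3]$, (1.4) and (G) give $F(x,v)\ge c(r)$.

Thus $F(x)\ge c(r)$ on all of $B_3$ except a set of measure $O(r^{-3})$. Fix $r$ large. By (2.2), $Q^+(F,F)(x,v)\ge c$ for $|v|\le3$. One more use of (1.4) gives (2).

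**Step 3)** *Positivity near the body.* Call $y\in\Omega^c$ *filled* if $F\ge c$ on $B(y,\eta)\times B_3$, for some $c,\eta>0$ independent of $F$ and of large $R$.

Suppose $y$ is filled and $[y,y']\subset\Omega^c$. Transport along this segment gives a uniform lower bound on $B(y',\eta')\times B$ for some velocity ball $B$. The gain term, followed by transport for a short time, enlarges $B$ by the factor $1.3$ at the cost of halving $\eta'$. After finitely many repetitions $y'$ is filled. By connectedness every point of $\Omega^c$ is filled.

Since $\partial\Omega$ is $C^2$, each point of $\overline{\Omega^c}$ has a relative neighborhood whose points all see one ball of $\Omega^c$. By compactness, for every $x$ we have $F(x)\ge c$ on a velocity ball of fixed radius inside $B_3$. This gives (3).

If $\Omega\subset B_1$ is convex, Steps 1 and 2 are uniform. Moreover, every $x$ has a half-space of directions that miss $\Omega$, so (3) follows from (2) by transport alone. ∎

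We may assume $\nu_\mu\ge c_0(1+|v|)$. Fix a barrier $W$ as in Proposition 2.1 with $c=c_0/2$, so large that $M\le W/2$ and $\Lambda M^w\le W/2$. The *truncated problem* is (1.4) with
$$G=F\wedge W,\qquad q=Q^+(G,G),\qquad\nu=\nu_G,\qquad j=j_F\wedge\Lambda.\tag{4.2}$$

**Lemma 4.2.** *If $F$ solves the truncated problem, $N(G)\le\Lambda$ and $\nu_G\ge\frac{c_0}2(1+|v|)$, then $F\le W$ and $F$ solves (3.1), (1.3). Also, a solution as in Proposition 4.1 that lies below a multiple of $W$ lies below $W$.*

*Proof.* Proposition 2.1 gives $\lambda M+\kappa q\le(\lambda+\kappa\nu)W$, so $F\le W$ by (1.4). Then $G=F$ and $j_F\le\Lambda$. For the second claim, the same computation shows that $F\le aW$ with $a\ge1$ implies $F\le aW/2$. ∎

**Lemma 4.3** (Compactness). *Let $F_n$ solve truncated problems with convergent data and $\lambda_n+\kappa_n\nu_n\ge c>0$. Let $R_n$ be constant or tend to infinity; the value $R_n=\infty$ is allowed. Along a subsequence $[F_n(x)-F(x)]\to0$ locally uniformly, up to the wall. The limit solves the limiting problem and is continuous in $x$ for the norm $[\,\cdot\,]$. If $|x_n|\to\infty$, the same holds for $F_n(x_n+\cdot)$, with a limit on $\mathbb R^3$.*

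*Proof.* We have $F_n\lesssim(1+|v|)W$. Up to a uniformly small error, we may therefore restrict (1.4) to $|v|\le V$ and $t\le T$.

Both $G_n$ and $v\cdot\nabla_xG_n$ are locally bounded in $L^2$. By the averaging lemma [13], velocity averages of $G_n$ against test functions are compact in $L^2_{loc}$. So we may assume $G_n(y)\rightharpoonup G(y)$ in $L^2_v$ for a.e. $y$. Put $q=Q^+(G,G)$ and $\nu=\nu_G$. By Lemma 2.3,
$$e_n(y):=\sup_{|v|\le V}\big(|q_n-q|+|\nu_n-\nu|\big)(y,v)\to0$$
boundedly for a.e. $y$. Polar coordinates give
$$\int_{B_V}\int_0^{T\wedge t_b}e_n(x-tv)\,dt\,dv\le V^2\int_{|x-y|\le VT}\frac{e_n(y)}{|x-y|^2}dy\to0,\tag{4.3}$$
locally uniformly in $x$. This handles $E_n$ and the integral term of (1.4).

For $x\in\partial\Omega$, the wall term contributes $\int K(x,y)j_n(y)\,dS(y)+o(1)$ to $j_{F_n}(x)$, uniformly in $x$. The kernel is independent of $n$, and the $C^2$ regularity gives
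$$0\le K(x,y)\lesssim|n(x)\cdot(x-y)|\,|n(y)\cdot(x-y)|\,|x-y|^{-4}\lesssim1.$$
Take $j_n$ weakly-$*$ convergent. Then $j_{F_n}$ converges pointwise, so $j_n$ converges in $L^1$. Since $K$ is bounded, $j_{F_n}$ then converges uniformly. This proves the convergence of $F_n$.

The same estimates show that $j_F$, and then $F$, are locally uniform limits of the expressions obtained from continuous $q,\nu,j$. Those expressions are continuous in $x$: by Sard's theorem, almost no ray from a given point is tangent to $\partial\Omega$. ∎

## 5. $L^2$–$L^6$ Splitting

Once vacuum is excluded, $\log F$ obeys a linear splitting of the kind used in [18], whatever the size of $F-M$. Let $\Phi=(\Phi_1,\dots,\Phi_5)$ be an orthonormal basis of $\mathrm{span}\{1,v,|v|^2\}$ in $L^2(M\,dv)$. Let $\varphi$ be a smooth even frequency cutoff equal to one near $0$. We identify symbols with their Fourier multipliers.

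**Proposition 5.1.** *Let $F\le W$ solve (3.1) for $|x|>r_0$, either on the torus or in $\mathbb R^3$ with $\lambda=0$. In the latter case assume $F\to M$ uniformly at infinity. Suppose that on $\{|x|>r_0\}$,*

- *$F\ge c$ for $|v|\le1$, and $\int(D(F)+\lambda H(F,M)^2)\,dx\le C$;*
- *off a set of volume at most $C$, we have $H(F(x),Me^{\pi(x)\cdot\Phi})^2\le CD(F(x))$, with these Maxwellians in a fixed compact set.*

*Then there are a function $p$ with Fourier support in that of $\varphi$, and a function $e$, such that*
$$\|p\|_6+\|\nabla p\|_2+\|e\|_2\lesssim1,$$
*and $|\pi-p|\le e$ off a set of bounded volume. In particular $\|H(F,M)\|_{L^6_x}\lesssim1$, uniformly in $R$.*

*Proof.* Put $\ell=\zeta\log(F/M)$ for $|v|\le1$, where $\zeta$ now cuts off $B_{r_0}$. Both $\ell$ and $d_F\le Q^+(F,F)+F\nu_F$ are bounded. So (1.2) shows that $S=v\cdot\nabla_x\ell$ is bounded in $L^2$.

Let $\Pi$ be the projection of $L^2(B_1)$ onto the span of $\Phi$. Off a set of bounded volume, $\|\ell-\pi\cdot\Phi\|_{L^2(B_1)}^2\lesssim D(F)$. Hence $\|(1-\Pi)\ell\|_{L^2_{x,v}}\lesssim1$.

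Multiplication by $iv\cdot\xi$ is injective on the span of $\Phi$ for $\xi\neq0$. Its least-squares left inverse $\Xi(\xi)$ is smooth and homogeneous of degree $-1$. Therefore
$$\Pi\ell=\big(\text{mean}+\varphi\,\Xi S\big)+\big((1-\varphi)\Xi S-\Xi\,v\cdot\nabla_x(1-\Pi)\ell\big).$$
In $\mathbb R^3$ this holds up to a polynomial, which vanishes because $\ell\to0$; there is no mean. On the torus the mean is $O(R^{-1})$, so its $L^6$ norm is $O(R^{-1/2})$.

Call the first bracket $p\cdot\Phi$. Its bounds follow from Plancherel's theorem and the Sobolev inequality. The second bracket is bounded in $L^2$, which gives $e$. Finally $H(F,M)$ is bounded, and it is $O(|p|+e+\sqrt{D(F)})$ off a set of bounded volume. ∎

## 6. Nonlinear Estimate

This section proves Theorem 1.4. By scaling we take $\kappa=1$. Let $\mathbf P$ be the projection onto the span of $\Phi$ in $L^2(M\,dv)$, and set
$$\mathcal L\chi=\int M_*(\chi+\chi_*-\chi'-\chi_*')\,dm,\qquad\chi_j=\mathcal L^{-1}(\mathbf I-\mathbf P)(v_j\Phi),$$
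$$\mathsf A_j=\int v_j\Phi\otimes\Phi\,M\,dv,\qquad\mathsf B_{jl}=\int v_l\chi_j\otimes\Phi\,M\,dv.$$
Repeated indices are summed. Write $\mathsf A=\xi_j\mathsf A_j$, $\mathsf B=\xi_j\xi_l\mathsf B_{jl}$ and $\mathsf T(\xi)=i\mathsf A+\mathsf B$.

**Lemma 6.1.** $|\chi_j|\lesssim\psi:=1+|v|^4$.

*Proof.* The positivity-preserving operator $K\chi=\int M_*(\chi'+\chi_*')\,dm$ is bounded on $L^2(M\,dv)$ [7]. By (2.2) it maps this space into locally bounded functions. Each component $\chi$ of $\chi_j$ satisfies $\nu_M|\chi|\le K|\chi|+C(1+|v|)^3$. Moreover,
$$K\psi/(\nu_M\psi)\to\int_0^1\big(y^2+(1-y)^2\big)dy=\tfrac23\qquad(|v|\to\infty).$$
Take $V$ large and then $C'$ large. Then $u=(|\chi|-C'\psi)_+$ vanishes on $B_V$ and satisfies $\nu_Mu\le Ku$. Since $\nu_M>\|K\|$ outside $B_V$, pairing with $u$ gives $u=0$. ∎

**Lemma 6.2.** *Let $U\ne0$, let $\varphi$ have small support, and put $\mathcal T=\varphi\mathsf T^{-1}$. The following maps are bounded:*
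$$\mathcal T,\ \mathcal T\nabla:\ L^{10/9}\to L^{5/2}\ \text{ and }\ L^{3/2}\to L^6,$$
$$\mathcal T\nabla:L^{20/13}\to L^{5/2},\qquad\mathcal T\nabla^2:L^2\to L^2.$$

*Proof.* The symmetric matrix $\mathsf A$ has eigenvalues $U\cdot\xi$ and $U\cdot\xi\pm\sqrt{5/3}\,|\xi|$. Let $a(\xi)$ be their smallest modulus.

The matrix $\mathsf B$ is the Gram matrix of the components of $\xi_j\chi_j$ for the form of $\mathcal L$. It is nonnegative, and $\mathsf Bz=0$ only if $(v\cdot\xi)(z\cdot\Phi)$ is a collision invariant. This forces $z\cdot\Phi$ to be constant. A nonzero constant is not an eigenvector of $\mathsf A$. Hence $\mathsf B\ge c|\xi|^2$ on each eigenspace of $\mathsf A$.

Split $z=z_0+z_1\in\mathbb C^5$ orthogonally, with $z_0$ in an eigenspace realizing $a(\xi)$. The other eigenvalues have modulus at least $|\xi|/2$. This fact and the pairing $\operatorname{Re}(\mathsf Tz\cdot\bar z_0)$ give
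$$|\xi||z_1|\lesssim|\mathsf Tz|+|\xi|^2|z|,\qquad|\xi|^2|z_0|\lesssim|\mathsf Tz|+|\xi|^2|z_1|.$$
For small $\xi$ we get $|\xi|^2|z|\lesssim|\mathsf Tz|$, and then $a|z|\le|\mathsf Az|\lesssim|\mathsf Tz|$. Thus
$$|\mathsf T^{-1}|\lesssim(a+|\xi|^2)^{-1}.$$

On the sphere, $U\cdot\omega$ is uniformly distributed in $[-|U|,|U|]$. So at every nonzero Mach number,
$$|\{|\xi|\le r,\ a(\xi)\le s\}|\lesssim sr^2/|U|.$$
It follows that $\varphi\mathsf T^{-1}\in L^{2,\infty}$, $|\xi|\varphi\mathsf T^{-1}\in L^{4,\infty}$ and $|\xi|^2\varphi\mathsf T^{-1}\in L^\infty$. We conclude by Hörmander's theorem [16, Theorem 1.11]: a symbol in $L^{b,\infty}$ maps $L^q$ to $L^r$ when $1<q\le2\le r<\infty$ and $1/q-1/r=1/b$. ∎

*Proof of Theorem 1.4.* **Step 1)** *Moment equations.* Replace $F$ by $M+\zeta(F-M)$. The equation then holds in $\mathbb R^3$ with a source $\sigma$, compactly supported in $x$ and bounded by $C(1+|v|)W$. Put $g=F-M$ and
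$$w=\int\Phi g,\qquad Z_{jl}=\int\big((\mathbf I-\mathbf P)(v_l\chi_j)\big)g,\qquad\Gamma_j=\int\chi_j\big(Q(g,g)+\sigma\big).$$
Testing the equation with $\chi_j$ gives
$$\int v_j\Phi g=\mathsf A_jw+\Gamma_j-\partial_l(\mathsf B_{jl}w+Z_{jl}).$$
With $\sigma_0=\int\Phi\sigma$, the conservation laws become
$$\mathsf Tw=\partial_j\partial_lZ_{jl}-\partial_j\Gamma_j+\sigma_0.\tag{6.1}$$

**Step 2)** *Structure of the right side.* By Lemma 2.4, Proposition 5.1 applies outside a large ball. Its function $p$ is smooth and tends to zero. Multiply it by $\zeta(x/r)$ with $r$ large, and call the result $p$ again. Since $\|\nabla(\zeta(\cdot/r))\|_3$ is independent of $r$, the number $\eta=\|p\|_\infty+\|\nabla p\|_2$ is as small as we wish. Moreover,
$$\varepsilon(x):=H(F,Me^{p\cdot\Phi})\in L^2\cap L^\infty,\qquad\int(1+|v|)^5|F-Me^{p\cdot\Phi}|\,dv\lesssim\varepsilon,$$
the last bound by Cauchy–Schwarz.

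Insert $g=M(e^{p\cdot\Phi}-1)+(F-Me^{p\cdot\Phi})$ and use Lemma 6.1:
$$w=p+\mathsf c(x)p+w',\qquad Z=Z^0(p)+Z',\qquad\Gamma=\Gamma^0(p)+\Gamma'.$$
Here $|\mathsf c|\lesssim\eta$, and $Z^0,\Gamma^0$ are smooth functions vanishing to second order at $0$. The remainders satisfy $|w'|+|Z'|\lesssim\varepsilon$. Outside a compact set $|\Gamma'|\lesssim(|p|+\varepsilon)\varepsilon$, so $\Gamma'\in L^{3/2}\cap L^\infty$. Finally,
$$\partial_lZ^0_{jl}(p)=\mathsf b_j(x)p,\qquad\partial_j\Gamma_j^0(p)=\mathsf b(x)p,\qquad|\mathsf b_j|+|\mathsf b|\lesssim|\nabla p|.$$

**Step 3)** *Improved decay.* Applying $\mathcal T$ to the right side of (6.1) gives $\varphi w$. Indeed, the difference lies in $L^6$ and has Fourier support in $\{0\}$. Hence $p=\mathcal Sp+y$, where
$$\mathcal Su=\mathcal T\big(\partial_j(\mathsf b_ju)-\mathsf bu\big)-\varphi(\mathsf cu),$$
$$y=\mathcal T\big(\partial_j\partial_lZ'_{jl}-\partial_j\Gamma_j'+\sigma_0\big)-\varphi w'+(1-\varphi)p.$$
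By Lemma 6.2 and Bernstein's inequality, $y\in L^{5/2}\cap L^6$. By Lemma 6.2 and Hölder's inequality, $\mathcal S$ has norm $O(\eta)$ on both $L^{5/2}$ and $L^6$. Thus $p=\sum_{i\ge0}\mathcal S^iy\in L^{5/2}$, and $H(F,M)\lesssim|p|+\varepsilon\in L^{5/2}$.

**Step 4)** *The whole space.* Return to the original $F$. Since it is bounded, $h\lesssim(1+|v|)^2(\sqrt F-\sqrt M)^2$. Interpolation with the moment of order $18$ gives
$$\int|v|h\,dv\lesssim H(F,M)^{5/3}\in L^{3/2}.$$
Testing (3.2) with a cutoff at scale $r$ yields
$$\int_{B_r}D(F)\,dx\lesssim\big\|H(F,M)^{5/3}\big\|_{L^{3/2}(|x|>r)}\to0.$$
So $Q(F,F)=0$, and $F$ is constant along characteristics. Its uniform limit at infinity gives $F\equiv M$. ∎

## 7. Results

We now construct the flows. We use the Leray–Schauder continuation principle [20] in the following form. Let $\mathcal Z$ be a nonempty closed bounded convex subset of a Banach space. A continuous compact map $[-1,1]\times\mathcal Z\to\mathcal Z$ has a connected set of fixed points whose projection is all of $[-1,1]$.

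*Proof of Theorem 1.2.* **Step 1)** *The truncated problem.* Take $c_0$ and $W$ from Section 4 for the given path, and fix $R$ large. Extend the path to $-1\le\tau\le0$ by $((1+\tau)\kappa_0,0,1)$. On this part $I(F)=0$, so by (3.3) the only solution of (3.1), (1.3) is $\mu$.

Let $\mathcal Z$ be the set of pairs with $0\le q\le Q^+(W,W)$ and $0\le\nu\le\nu_W$, in the norm $\iint(|q|+(1+|v|)^{-5}|\nu|)$. Given $(\tau,q,\nu)$, equation (1.4) with $j=j_F\wedge\Lambda$ has a unique solution. Indeed, transport from wall to wall preserves $|n\cdot v|\,dS\,dv$. So the map $j\mapsto j_F\wedge\Lambda$ is Lipschitz on $L^1(\partial\Omega)$ with constant at most
$$\sup_{y\in\partial\Omega}\int_{n\cdot v<0}M^we^{-\lambda t_b(y,-v)}|n\cdot v|\,dv<1.$$

Map $(\tau,q,\nu)$ to $(Q^+(G,G),\nu_G)$, where $G=F\wedge W$. This map is continuous by dominated convergence. It is compact by velocity averaging and Lemma 2.3, as in Lemma 4.3. We obtain a connected set $\mathcal C$ of solutions of the truncated problem. Formula (1.4) determines $F(x)\in L^1_v$ for every $x$, so we may take it to hold everywhere.

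By Lemma 4.3, $N(G)$ and $\iota(G)=\inf\nu_G/(1+|v|)$ are continuous on $\mathcal C$. Consider the closed set
$$\Sigma=\{N(G)\le\Lambda,\ \iota(G)\ge c_0/2\}\subset\mathcal C.$$
It contains $\mu$, the only fixed point at $\tau=-1$. By Lemma 4.2 its elements solve (3.1), (1.3) and lie below $W$. By Proposition 4.1 they satisfy $\iota\ge c_0$.

If $N<\Lambda$ throughout $\Sigma$, then $\Sigma$ is also open, and so equals $\mathcal C$. Thus there is a solution $F_R\le W$ at a parameter $\tau_R\in[0,1]$, such that either $\tau_R=1$ and $N(F_R)\le\Lambda$, or $N(F_R)=\Lambda$.

**Step 2)** *The limit $R\to\infty$.* Take a sequence along which one alternative holds and $\tau_R\to\tau$. Lemma 4.3 gives a mild solution $F\le W$ in $\Omega^c$ with $N(F)\le\Lambda$ and $\nu_F\ge c_0(1+|v|)$. Propositions 3.1, 4.1 and 5.1, with Fatou's lemma, give (1.5) and $H(F,M)\in L^6$.

By the $L^6$ bound, every limit of translates $F(x_n+\cdot)$ with $|x_n|\to\infty$ equals $M$. Lemma 4.3 therefore shows that $[F(x)-M]\to0$ at infinity. By (2.2), $Q^+(F,F)-\nu_FM\to0$ uniformly in $v$. Since $E(t)\le e^{-\kappa c_0(1+|v|)t}$, formula (1.4) gives $\sup_v|F-M|\to0$. So $F$ is a steady flow.

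**Step 3)** *No loss of amplitude.* Suppose $[F_R(x_R)]=\Lambda$. If $x_R$ has a bounded subsequence, then $N(F)=\Lambda$ by locally uniform convergence.

Otherwise $F_R(x_R+\cdot)$ converges along a subsequence to a solution $F_\infty$ on $\mathbb R^3$ with $[F_\infty(0)]=\Lambda$. As in Step 2, $\int D(F_\infty)<\infty$ and $F_\infty\to M$ uniformly at infinity.

If $U_\tau\neq0$, Theorem 1.4 gives $F_\infty\equiv M$. If $U_\tau=0$, then $\theta_\tau\equiv1$ and $I(F_R)\to0$. So $D(F_\infty)=0$, and again $F_\infty\equiv M$. In both cases $[M]=\Lambda$. Since $[M]\le N(F)\le\Lambda$, we obtain $N(F)=\Lambda$. ∎

*Proof of Theorem 1.3.* **Step 1)** *Part (a).* Use the path $(\kappa,\tau\Lambda e,1)$. At $\tau=1$ any steady flow has $N(F)\ge[M]\ge1+\Lambda$. So the second alternative of Theorem 1.2 holds.

Suppose $D(F)\equiv0$. Then each $F(x)$ is a Maxwellian, and $F$ is constant along characteristics. Two Maxwellians that agree on an open set coincide. So $F(x)=M$ for large $|x|$, and then for all $x$ by a chain of segments. Condition (1.3) forces $U=0$, whence $N(F)=[\mu]$, a contradiction. Thus $I(F)>0$ by (1.5), and in particular $s>0$.

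**Step 2)** *Part (b).* Use a path with two legs. The first is $(\kappa_0,tU,1+t(\theta-1))$ for $0\le t\le1$. On the second, $\kappa$ increases from $\kappa_0$ to $\Lambda$. Let $\Lambda_0$ be the maximum of $[M]\,(1+[\sup_xM^w])$ on the first leg. By Theorem 1.2, it suffices to show that for small $\kappa_0$ the construction cannot end with $N(F)=\Lambda$ on the first leg with $t<1$.

Suppose it does, for $\kappa_0=\kappa_n\to0$. Rescale space by $\kappa_n$. The collision strength becomes one, the body becomes $\kappa_n\Omega\subset B_1$, and the relation $\lambda=1/R$ is preserved. We use the uniformity in Proposition 4.1, the second part of Lemma 4.2 (taking the exponents in the construction large enough), and Proposition 5.1. They give the flows $F_n$ a common barrier, a common lower bound on $\nu$, and a common $L^6$ bound. By (3.3), $\int D(F_n)\lesssim\kappa_n^2$.

Take arbitrary points $x_n$ and pass to a subsequence with convergent data. Seen from $x_n$, the body shrinks to a point or escapes to infinity. The interior part of the proof of Lemma 4.3 gives a limit that solves the equation on almost every line and has $D=0$. As in Steps 2 and 3 of the preceding proof, this limit is $M$. Hence (1.4) and (4.3) yield
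$$F_n(x_n,v)\le M(v)+\mathbf 1_{t_b<\infty}M^w(x_b,v)j_{F_n}(x_b)+r_n(v),\qquad[r_n]\to0.$$
If $x_n$ is on the wall and $n\cdot v>0$, then $t_b=\infty$ by convexity. So $\sup j_{F_n}\le[M]+o(1)$. Using the same inequality for general $x_n$ gives $N(F_n)\le\Lambda_0+o(1)<\Lambda$, a contradiction. ∎
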